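# The algebraic Birkhoff conjecture for wire billiards in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a closed analytic curve in $\mathbb R^n$ whose wire billiard has a rational first integral is an ellipse or an orbit of a one-parameter group of rotations. There is no restriction on the dimension or on the degree of the integral. In contrast with the plane, the theorem fails for non-closed curves: we exhibit an integrable rational quintic in $\mathbb R^3$. We also disprove the Ivrii conjecture for nice wires, in every period $q\ge3$.

## 1. Introduction

A *wire* is a smooth embedded closed curve $\gamma\subset\mathbb R^n$ with nowhere vanishing curvature $k$. For an oriented chord from $\gamma(x)$ to $\gamma(y)$, let $\alpha$ and $\beta$ be its angles with $\gamma'(x)$ and $\gamma'(y)$. In the wire billiard of Bialy, Mironov and Tabachnikov [BMT], the chord $(x,y)$ reflects to $(y,z)$ if the two chords make the same angle with $\gamma'(y)$. A short chord has a unique short reflected chord. For the *nice* wires of [BMT], recalled in §8, reflection is a twist map of the whole cylinder of chords.

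Two families of integrable wires are known: ellipses, and *closed helices*, that is, closed orbits of one-parameter groups of rotations. Section 8 of [BMT] poses the following problems.

1. Prove that a wire whose phase cylinder is foliated by invariant circles is a closed helix.
2. Decide whether there are non-planar analogues of ellipses. In particular, find the algebraic wires with a rational first integral.
3. Decide whether the periodic orbits of a nice wire have measure zero (the Ivrii conjecture), starting with period three.

**Previous results.** In the plane, the first statement is Bialy's theorem [B]. The planar polynomial Birkhoff conjecture was posed by Bolotin [Bo] and proved by the combined work of Bialy–Mironov [BM1] and Glutsyuk [G1]. Glutsyuk [G2] extended it to rational integrals. These planar results hold even for arcs, and they rest on projective duality and the singularities of plane curves.

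For $n\ge3$, Dragović and Mironov [DM] treated integrals of degree one in the velocity, which lead to helices. I know of no classification in higher degree. Both [DM] and the survey [BM2] ask for a closed non-planar integrable wire in $\mathbb R^3$.

The planar Ivrii conjecture holds for periods three [R] and four [GK]. It fails for projective reflection laws [P], and for multivalued wire billiards in period two [BMT].

**New results.**

**Theorem 1.** *For a real-analytic wire $\gamma\subset\mathbb R^n$ the following are equivalent.*

*(a) $\gamma$ lies on an algebraic curve, and reflection of short oriented chords preserves a nonconstant function $I_0+I_1\,|\gamma(y)-\gamma(x)|$, where $I_0,I_1$ are real rational functions of the two endpoints.*

*(b) There is a nonconstant function $\Phi(x,p)$, rational in $p$ with real-analytic coefficients, such that $\Phi(x,\cos\alpha)=\Phi(y,\cos\beta)$ for all short oriented chords.*

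*(c) $\gamma$ is an ellipse or a closed helix.*

Condition (a) is the algebraic integrability proposed in [BMT]. It includes rational functions on the space of oriented lines, and it requires invariance under only one branch of the reflection law. Condition (b) does not assume that $\gamma$ is algebraic. It includes the integrals polynomial in the velocity of [DM], of any degree.

A closed helix spans a space of even dimension, and the phase cylinder of a non-circular ellipse is not foliated by invariant circles. This gives:

**Corollary.** *Among analytic wires satisfying (a) or (b), the conjecture in Problem 1 holds in every dimension, and every such wire in $\mathbb R^3$ is a planar ellipse.*

I do not prove that conjecture for merely continuous foliations.

The planar theorems are local. Theorem 1 cannot be, because of the following new integrable billiard.

**Theorem 2.** *The non-planar rational quintic*
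$$\gamma(x)=\Big(\tan\tfrac x2-4\sin x,\ \ 4\cos x+4\cos2x,\ \ 4\sin x+4\sin 2x\Big),\qquad |x|<\pi,$$
*is embedded and has positive, nonconstant curvature. Its wire billiard has the rational first integral $\cos(y-x)$, and short chords reflect by $z-y=y-x$.*

Finally, Problem 3 has a negative answer.

**Theorem 3.** *For every $q\ge3$ there is a $C^\infty$ nice wire in $\mathbb R^{9q+2}$, arbitrarily $C^1$-close to a circle, with a nonempty open set of periodic points of period $q$.*

The heart of the paper is (a)$\Rightarrow$(c). Generalized Jacobians show that the complex level curves of the integral cover one-dimensional algebraic groups (§3). The Hodge index theorem then forces the reflection, a priori a correspondence of high degree, to be birational (§4). Birational wire billiards are classified in §5. Section 6 treats (b), and §§7–8 prove Theorems 2 and 3.

## 2. Short chords

In §§2–6 the wire is analytic. We may assume that it lies in no hyperplane.

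Put $F(x,y)=|\gamma(y)-\gamma(x)|^2$. Near the diagonal let $L$ be the analytic square root of $F$ with the sign of $\delta=y-x$, so that $L(y,x)=-L(x,y)$. Let $s$ be arc length and let $\theta$ be the Lazutkin parameter, $d\theta=k^{2/3}ds$. If $\gamma$ is parametrized by $\theta$, then
$$L=s(y)-s(x)-\frac{\delta^3}{24}+O(\delta^5),\qquad L_x=-s'(x)+\frac{\delta^2}8+O(\delta^4). \tag{1}$$
So $L_x(x,\cdot)$ is invariant under a unique nontrivial analytic involution germ $\sigma_x$ fixing $x$. Reflection of short chords is $T(x,y)=(y,z)$ with $z=\sigma_y(x)$. In the Lazutkin parameter,
$$T(x,\delta)=\big(x+\delta,\ \delta+O(\delta^3)\big). \tag{2}$$
In any parameter $L_x\circ T=-L_y$, so $T$ preserves $\omega=dx\wedge dL_x=L_{xy}\,dx\wedge dy$.

**Lemma 2.1.** *Suppose that $\alpha=\beta$ for all short chords, or that $z=2y-x$ in some analytic parameter $x\in\mathbb R/\mathbb Z$. Then $\gamma$ is a closed helix.*

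*Proof.* In the first case $L_x+L_y=0$ in the arc length parameter, so $L$ depends only on $y-x$.

In the second case, invariance of $\omega$ for irrational $\delta$ shows that $L_{xy}$ depends only on $\delta$. By analyticity this holds for $0\le\delta\le1$. Hence
$$2|\gamma'(x)|=L_x(x,x+1)-L_x(x,x)=\int_0^1L_{xy}\,d\delta$$
is constant. So $L_x$, and then $L$, depend only on $y-x$.

In both cases, shifts of the parameter preserve all distances on $\gamma$. They extend to a one-parameter group of isometries of $\mathbb R^n$, which fixes the centroid. ∎

Until the end of §5, assume (a). Let $C$ be the smooth projective complex curve normalizing the Zariski closure of the wire. Then $\gamma$ is a generically injective meromorphic map $C\dashrightarrow\mathbb C^n$, and the wire is a component of $C(\mathbb R)$. We extend the dot product bilinearly, so that $F$ belongs to $K=\mathbb C(C\times C)$.

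**Lemma 2.2.** *$F(x,\cdot)$ is a square in $\mathbb C(C)$ for only finitely many $x$. In particular $L\notin K$.*

*Proof.* Let $D$ be the polar divisor of $\gamma$. For $x$ outside $D$, the function $F(x,\cdot)$ lies in $H^0(C,2D)$, where the squares form a Zariski closed cone. So it suffices to find one non-square.

Take $x$ on the wire. On the wire, $F(x,\cdot)$ is positive except for one double zero. An analytic square root would change sign exactly once on a circle, which is impossible. ∎

Using chords of both orientations, we see that $I_0+I_1L$ and $I_0-I_1L$ are both $T$-invariant. Their sum or their product is a nonconstant real integral $I\in K$.

**Lemma 2.3.** *After a Möbius change of $I$, we have $I=t^j$ with $j\geq1$, where $t=\delta+O(\delta^2)$ is analytic near the whole real diagonal and $t\circ T=t$.*

*Proof.* In the Lazutkin parameter write $I=\sum_{i\ge i_0}c_i(x)\delta^i$, with meromorphic $c_i$. By (2), the coefficient of $\delta^{i+1}$ in $I\circ T-I$ is $c_i'$ plus a linear combination, with analytic coefficients, of the earlier $c_l$ and their derivatives. Thus the leading coefficient of any integral is constant, and by induction no $c_i$ has a pole on the wire.

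After inverting $I$ or subtracting a constant, and rescaling, $I=\delta^j(1+O(\delta))$ with $j\ge1$. A quotient of convergent power series that is a formal power series is convergent. Hence $t=I^{1/j}$ is analytic. Finally, $(t\circ T)/t$ is a root of unity that tends to $1$ at the diagonal. ∎

For small $t>0$ the level set $\Gamma_t$ is an invariant circle. It carries the nowhere vanishing invariant form $\omega/dI$, so $T|_{\Gamma_t}$ is conjugate to a rigid rotation. Its rotation number is positive and continuous in $t$, and tends to $0$ with $t$.

## 3. The level curves cover algebraic groups

Let $\hat K=K(L)$, with the automorphism $\rho:L\mapsto-L$ over $K$. Derivatives in $x$ and $y$ are now taken with respect to a fixed nonconstant rational function on $C$.

Let $\hat B$ be the algebraic closure of $\mathbb C(I)$ in $\hat K$. Its elements are meromorphic functions of $t$, hence $T$-invariant. Put
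$$\hat N_1=\hat B(x,L_x),\qquad \hat N_2=\hat B(y,L_y),$$
where adjoining $x$ or $y$ means adjoining the corresponding copy of $\mathbb C(C)$. Together these fields generate $\hat K$. Pull-back by $T$ is a $\hat B$-isomorphism $T^*:\hat N_1\to\hat N_2$ that commutes with $\rho$.

Realize an algebraic closure $\bar B$ of $\hat B$ by convergent Puiseux series in $t$. Any algebraic object over $\bar B$ can then be specialized to small $t>0$.

Let $\Sigma$ and $S$ be the smooth projective curves over $\bar B$ with function fields $\hat K\otimes_{\hat B}\bar B$ and $\hat N_1\otimes_{\hat B}\bar B$. The inclusion and $T^*$ give finite maps $\pi_1,\pi_2:\Sigma\to S$. The relative form $\eta=(dx\wedge dL_x)/dI$ is a nonzero rational 1-form on $S$, and
$$\pi_1^*\eta=\pi_2^*\eta .$$

**Lemma 3.1.** *There are a group $G$, either an elliptic curve or $\mathbb G_m$, a nonconstant rational map $\phi:S\dashrightarrow G$, and an element $\tau\in G(\bar B)$ of infinite order, with the following properties. The form $\eta$ is the pull-back of an invariant form $\eta_G$, and, in additive notation,*
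$$\phi\pi_2=\phi\pi_1+\tau. \tag{3}$$

*Proof.* By Rosenlicht's theorem [S, Ch. V], every rational 1-form on a curve is the pull-back of an invariant form under a rational map to a connected commutative algebraic group, namely a generalized Jacobian. Choose such a triple $(G,\phi,\eta_G)$ for $\eta$ with $\dim G$ minimal. (A similar use of minimality appears in [HI].)

The map $\psi=\phi\pi_2-\phi\pi_1$ satisfies $\psi^*\eta_G=0$. The differences $\psi(P)-\psi(Q)$ generate a closed connected subgroup $H$. For some $m$, it is the image of the map $(P_i,Q_i)\mapsto\sum_{i=1}^m(\psi(P_i)-\psi(Q_i))$. This map pulls $\eta_G$ back to zero, so $\eta_G|_H=0$ and $\eta_G$ descends to $G/H$. By minimality $H=0$. Thus $\psi$ is a constant $\tau$.

If $q\tau=0$, the nonconstant map $\phi\pi_1$ is $T^q$-invariant on $\Gamma_t$. This is impossible when the rotation number is irrational. So $\tau$ has infinite order.

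By (3), the closure of $\phi(S)$ is an irreducible curve invariant under translation by $\tau$. Its stabilizer is infinite, so it is a coset of a one-dimensional subgroup. By minimality, $\dim G=1$. Finally $G\ne\mathbb G_a$, since $\int_{\Gamma_t}\eta\ne0$. ∎

The involution $\rho$ acts nontrivially on $\hat B$. Otherwise it would act on $\Sigma$ and $S$ over $\bar B$, commute with the $\pi_i$, and send $\eta$ to $-\eta$. Then $\phi\rho+\phi$ would be constant, and (3) would give $\tau=-\tau$.

We can therefore remove the square root. Put $B=\hat B\cap K$ and $N_i=\hat N_i\cap K$. Then $\hat K=K\otimes_B\hat B$ and $\hat N_i=N_i\otimes_B\hat B$. Consequently:

- $B$ is algebraically closed in $K$. We have $K\bar B=\bar B(\Sigma)$ and $N_i\bar B=\pi_i^*\bar B(S)$.
- $N_1$ contains $x$ and $L_x^2$, and $N_2$ contains $y$ and $L_y^2$. Also $N_1N_2=K$ and $T^*N_1=N_2$.

## 4. The reflection is birational

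**Proposition 4.1.** *$T$ is a birational map of $C\times C$. The curve $\Sigma$ is an elliptic curve or $\mathbb P^1\supset\mathbb G_m$, and $T$ acts on it as a group translation of infinite order.*

We use the standard space of divisor classes on all models of a surface; see [BFJ]. For the function field $E$ of a complex surface, let $\mathcal H(E)$ be the direct limit of the spaces $\mathrm{NS}(X)\otimes\mathbb Q$ over its smooth projective models $X$. We need two facts.

- *Hodge index theorem.* The intersection form is negative definite on the orthogonal complement of a class with positive square.
- For a finite extension $E'/E$, pull-back embeds $\mathcal H(E)$ in $\mathcal H(E')$ and multiplies intersection numbers by $[E':E]$. The average $\mathrm{av}_E\,\xi$ of the conjugates over $E$ of a class $\xi$ lies in $\mathcal H(E)$.

*Proof.* Let $\mathcal R\subset G$ be the finite set of branch values of $\phi$. If $G=\mathbb G_m$, the points $0$ and $\infty$ are not counted.

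Suppose first that $\mathcal R$ is empty. Then $\phi^{-1}(G)$ is a group of the same type as $G$, and $\phi$ is an isogeny. By (3), $\pi_2-\pi_1$ takes values in a finite set, so it is a constant, of infinite order. Hence $N_1\bar B=N_2\bar B$, and so $N_1=N_2=K$. The proposition follows in this case.

Now suppose $\mathcal R\neq\emptyset$. We derive a contradiction in three steps.

**Step 1: a product structure.** Let $Y=N_1\cap N_2$. Embed $\bar B(G)$ in $K\bar B$ by means of $\phi\pi_1=\phi\pi_2-\tau$. Its image lies in $N_1\bar B\cap N_2\bar B=Y\bar B$. Hence $K/Y$ is finite.

Over $G$, the field $N_1\bar B$ has branch set $\mathcal R$, and $N_2\bar B$ has branch set $\mathcal R-\tau$. Since $\tau$ has infinite order, neither set contains the other. Over a point of $\mathcal R\setminus(\mathcal R-\tau)$, the normal closure of $N_2\bar B/Y\bar B$ is unramified while $N_1\bar B$ is ramified. Minimal polynomials over $Y$ of elements of $K$ stay irreducible over $Y\bar B$. So $N_1$ is not contained in the normal closure of $N_2/Y$. The same holds with the indices exchanged.

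Let $\Omega$ be the normal closure of $K/Y$. Put
$$U_i=\mathrm{Gal}(\Omega/N_i),\qquad U=U_1\cap U_2=\mathrm{Gal}(\Omega/K).$$
Let $H_i$ be the largest normal subgroup of $\mathrm{Gal}(\Omega/Y)$ contained in $U_i$. We have just shown that $H_i\not\subset U$. The groups $V_i=UH_i\subset U_i$ satisfy
$$V_1\cap V_2=U,\qquad V_1V_2=V_2V_1=:V .$$
Let $Z$ be the fixed field of $V$, and put $\mu_i=[V:V_i]$. Then $Y\subset Z\subset K$ and $[K:Z]=\mu_1\mu_2$.

**Step 2: equality in the Hodge inequality.** Normalize the intersection form on $\mathcal H(\Omega)$ so that it is the usual one on $\mathcal H(K)$. Let $\xi_1,\xi_2$ be the nef classes of the curves $x=\mathrm{const}$ and $y=\mathrm{const}$. Then $\xi_1\cdot\xi_2=1$, and $V_i$ fixes $\xi_i$. Put $c_i=\mathrm{av}_Z\,\xi_i$.

Every $v\in V$ can be written as $v_2v_1$ with $v_i\in V_i$. So $v\xi_1\cdot\xi_2=\xi_1\cdot v_2^{-1}\xi_2=1$. Therefore
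$$c_1\cdot c_2=1. \tag{4}$$

We claim that $c_1^2>0$. Take $h\in H_2\setminus U$. It fixes $y$ and $L_y^2$, so $x'=h(x)$ differs from $x$. The conjugates of $\xi_1$ are nef, and $\xi_1\cdot h\xi_1>0$ if $x$ and $x'$ are algebraically independent. So it suffices to prove this independence.

Suppose instead that $x'$ is an algebraic function of $x$. For a general fixed $x$ we have $L_y(x',y)^2=L_y(x,y)^2$ for all $y$. Thus $L(x',y)=\pm L(x,y)+c$ for some constant $c$, and
$$F(x',y)-F(x,y)=\pm2cL(x,y)+c^2 .$$
Lemma 2.2 forces $c=0$. Then $(\gamma(x')-\gamma(x))\cdot\gamma'(y)=0$ for all $y$. As the wire lies in no hyperplane, $\gamma(x')=\gamma(x)$, and hence $x'=x$. This contradiction proves the claim. Likewise $c_2^2>0$.

The points $v(x)$, for $v\in V/V_1$, define a rational map from a model of $Z$ to $\mathrm{Sym}^{\mu_1}C$. The class $\mu_1c_1$ is the pull-back of the divisor $x_0+\mathrm{Sym}^{\mu_1-1}C$. So it is an integral class in $\mathcal H(Z)$, and its square there is a positive integer $m_1$. In our normalization this reads $c_1^2=m_1\mu_2/\mu_1$. Similarly $c_2^2=m_2\mu_1/\mu_2$ for a positive integer $m_2$. By (4),
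$$c_1^2\,c_2^2=m_1m_2\ge1=(c_1\cdot c_2)^2 .$$
By the Hodge index theorem, $c_2$ is a positive multiple of $c_1$.

**Step 3: too many periodic curves.** Let $B'$ be a finite extension of $\hat B$ over which $G,\phi,\tau$ are defined. The field $E=B'(G)\subset YB'$ is the function field of a surface fibred in groups. Translation by $\tau$ is a birational map $T_0$ of this surface.

The isomorphism $T^*:N_1B'\to N_2B'$ restricts to $T_0^*$ on $E$, and it sends $\xi_1$ to $\xi_2$. Hence
$$T_0^*\,\mathrm{av}_E\,\xi_1=\mathrm{av}_E\,\xi_2 .$$
Since $KB'=K\otimes_ZZB'$, we have $\mathrm{av}_{ZB'}\,\xi_i=c_i$, and so $\mathrm{av}_E\,\xi_i=\mathrm{av}_E\,c_i$.

The class $R=\mathrm{av}_E\,c_1$ is an average of nef classes with positive square, so $R^2>0$. By Step 2, $T_0^*R$ is a positive multiple of $R$. As $T_0^*$ is an isometry of $\mathcal H(E)$, we get $T_0^*R=R$.

Fix a projective model of $E$, with hyperplane class $A$ and homogeneous coordinates $s_i$. The classes $A_q=(T_0^q)^*A$ satisfy $A_q^2=A^2$ and $A_q\cdot R=A\cdot R$. By the Hodge index theorem, $A\cdot A_q$ is bounded.

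Since $T_0^q\ne\mathrm{id}$, some section $s_i\,(T_0^q)^*s_j-s_j\,(T_0^q)^*s_i$ is nonzero. Its zero divisor has degree $A^2+A\cdot A_q$ and contains every curve fixed pointwise by $T_0^q$. So the number of such curves is bounded independently of $q$.

On the other hand, if the rotation number of $\Gamma_t$ lies in $\frac1q\mathbb Z$, then $T^q$ is the identity on $\Gamma_t$. By (3), $q\tau(t)=0$, so $T_0^q$ fixes the corresponding fibre pointwise. The number of such $t$ in a fixed interval $(0,t_0)$ tends to infinity with $q$. This is the contradiction. ∎

## 5. Proof that (a) implies (c)

By Proposition 4.1, for general $y$ the germ $\sigma_y$ extends to a nontrivial involution of $C$ fixing $y$.

A curve of genus at least two has only finitely many automorphisms, so this is impossible there. In genus one, $\sigma_y(x)=2y-x$ in the flat coordinate, and Lemma 2.1 applies.

So let $C=\mathbb P^1$, with a coordinate in which the wire is $\mathbb R\cup\{\infty\}$. A Möbius involution fixing $y$ is a point reflection in the variable $1/(x-y)$. Thus
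$$\frac1{x-y}+\frac1{z-y}=g(y). \tag{5}$$
By (2), $\theta(x)+\theta(z)-2\theta(y)=O((x-y)^3)$, which gives $g=\theta''/\theta'$.

The function $\theta'^{\,6}=|\gamma'\wedge\gamma''|^4/|\gamma'|^6$ is rational. The form $d\theta$ is regular and nonzero on the wire, including at $\infty$. Hence
$$g(y)=\sum_i\frac{\kappa_i-1}{y-y_i},\qquad \kappa_i\ne1,\qquad \sum_i(1-\kappa_i)=2. \tag{6}$$
The poles $y_i$ are non-real. They come in conjugate pairs with equal $\kappa_i$.

**Lemma 5.1.** *Each $\kappa_i$ is $0$ or $1/m$ for an integer $m\ge2$.*

The proof is a singularity confinement argument. Related restrictions on residues occur in Glutsyuk's classification of dual billiards on a conic [G2].

*Proof.* Let $X=x-y_i$, viewed as a function on $\Sigma$, and write $T$ as $w\mapsto w+\tau$. Put
$$\zeta(w)=\frac{X(w)}{X(w+\tau)-X(w)}.$$
Equation (5) becomes
$$\zeta(w)-\zeta(w-\tau)=1+X(w)\,g(y_i+X(w)).$$
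The right side equals $\kappa_i$ at every zero of $X$.

Suppose $X$ has a zero in the group. Take a maximal string of zeros $w_1,\dots,w_m$, where $w_l=w_0+l\tau$. It is finite because $\tau$ has infinite order. Then $\zeta(w_0)=-1$ and $\zeta(w_m)=0$. Summing the equation along the string gives $m\kappa_i=1$.

Otherwise the group is $\mathbb G_m$, and $X$ vanishes at $0$ or $\infty$. That point is fixed by $T$. The multiplier of $T$ there is not a root of unity, so $\zeta$ is finite there. Hence $\kappa_i=0$. ∎

The numbers $1-\kappa_i$ for the poles in the upper half-plane lie in $[\frac12,1]$ and sum to $1$. This leaves two cases.

**One conjugate pair, with $\kappa=0$.** Then $\theta'=c/|y-y_1|^2$ on the wire, so $\theta$ is proportional to an angle coordinate on $\mathbb{RP}^1$. The reflection $\theta\mapsto2\theta(y)-\theta$ is a Möbius involution satisfying (5), so it is $\sigma_y$. By Lemma 2.1, $\gamma$ is a closed helix.

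**Two conjugate pairs, with $\kappa=\frac12$.** Then $g=-P'/2P$, where $P$ is a quartic with simple roots. We show that $\gamma$ is an ellipse.

*The invariant pencil.* Choose a symmetric polynomial $Q_0(x,y)$, of degree two in each variable, with $Q_0(x,x)=P(x)$. Put
$$\lambda=\frac{Q_0}{(x-y)^2}=\frac{P(y)}{(x-y)^2}+\frac{P'(y)}{2(x-y)}+a(y),$$
where $a$ is a polynomial. By (5) and symmetry, $\lambda$ is an integral. For every $y\in\mathbb C$, the function $\lambda(\cdot,y)$ is nonconstant and has at most one finite critical value.

It follows that no polynomial $Q_c=Q_0-c(x-y)^2$ has a factor depending on one variable only. Each $Q_c$ is squarefree, because $Q_c(x,x)=P(x)$ has four simple roots. Its discriminant in $x$ is $4cP(y)$ plus a fixed polynomial of degree at most four. So $Q_c$ is irreducible for large $c$.

Every integral in $K$ is constant on the circles $\Gamma_t$, and therefore lies in $\mathbb C(\lambda)$. By (5), $T$ preserves $dx\wedge dy/(x-y)^2$ as well as $\omega$. Hence
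$$(x-y)^4L_{xy}^2=f(\lambda) \tag{7}$$
for a rational function $f$. By (1), $f$ has a zero of order three at $\infty$.

*The poles of $f$ have order one or three.* Let $F$ vanish to order $m\geq0$ along a component of $\{Q_c=0\}$. If $m$ is even, $L$ is holomorphic at a general point of this component. If $m$ is odd, $L_{xy}^2$ has order exactly $m-4$ along it, since the component is neither horizontal nor vertical. As $Q_c$ is squarefree, the assertion follows from (7).

*$f$ has only one pole.* Let $y_0$ be a pole of $\gamma$, of order $d$, and put $u=y-y_0$. The function $F_x=-2\gamma'(x)\cdot(\gamma(y)-\gamma(x))$ has a pole of order exactly $d$ along $u=0$, because the vectors $\gamma'(x)$ span $\mathbb C^n$. So
$$F=u^{-m}(a_0(x)+a_1(x)u+\cdots),\qquad a_l\in\mathbb C(x),\quad a_0\ne0,\quad m\ge d\geq1 .$$
By (7), for general $x$ the function $L_{xy}$ stays bounded as $u\to0$, and hence so does $L_x$. This forces $a_0$ to be constant. Together with $F_x=2LL_x$, it also gives
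$$d\le m/2. \tag{8}$$

Since $a_0$ is constant, all coefficients of the expansion of $L$ in $u$ are rational in $x$. Thus $f(\lambda(x,y_0))$ is a square in $\mathbb C(x)$. Every pole of $f$ has odd order, so it is a finite critical value of $\lambda(\cdot,y_0)$. There is at most one such value, say $c$.

We conclude that $f$ is a constant multiple of $(\lambda-c)^{-3}$. With $Q=Q_c$, this says
$$L_{xy}=\mathrm{const}\cdot(x-y)\,Q^{-3/2}.$$

*The degree of $\gamma$.* Let $\Delta(y)\not\equiv0$ be the discriminant of $Q$ in $x$. It has degree at most four. Elementary integration in $x$ gives
$$L_y=\frac{\text{polynomial}}{\Delta(y)\sqrt Q}+b(y).$$
Since $L_y/L_{xy}\in K$, we have $b(y)\in\sqrt Q\,K$. As $Q(\cdot,y)$ is not a square for general $y$, this forces $b=0$.

The function $L_y$ has a pole of order $m/2+1$ along $u=0$. So by (8), $\Delta$ vanishes at $y_0$ to order at least $d+1$. The poles of $\gamma$ are non-real and come in conjugate pairs. Since $\deg\Delta\le4$, there is exactly one pair, and both poles are simple:
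$$\gamma(y)=\gamma(\infty)+\frac{v}{y-y_0}+\frac{\bar v}{y-\bar y_0}.$$
This is an affine image of a circle, hence an ellipse. ∎

## 6. Integrals rational in the momentum

Assume (b). Reversing chords shows that $\Phi(x,-p)$ is also an integral. An integral independent of $p$ is constant. So the sum or the product of $\Phi(x,\pm p)$ has the form $\Psi(x,p^2)$, where $\Psi(x,r)$ is rational and nonconstant in $r$, and
$$\Psi(x,\cos^2\alpha)=\Psi(y,\cos^2\beta). \tag{9}$$

**Algebraic wires.** For each fixed $y$, both $\cos^2\alpha$ and the right side of (9) belong to $\mathbb R(C)$ as functions of $x$. So the rational function $r\mapsto\Psi(\cdot,r)$ takes values in $\mathbb R(C)$ at infinitely many elements of $\mathbb R(C)$. By interpolation it is defined over $\mathbb R(C)$. Thus (a) holds, and so does (c).

**Non-algebraic wires.** We show that this case cannot occur. Let $M$ be the real Zariski closure of the wire. It is irreducible, and we suppose $\dim M\ge2$.

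**Lemma 6.1.** *Let $f$ be an analytic vector-valued function on an arc of $\gamma$. Near every point outside a discrete set, $f$ extends analytically to a smooth open subset $O\subset M$ so that every polynomial identity in $(a,f(a),b,f(b))$ valid on the arc remains valid for $a,b\in O$.*

*Proof.* Let $W$ be the Zariski closure of the graph of $f$. It is irreducible and dominates $M$, and the identities hold on $W\times W$. Outside a discrete set, the graph consists of points where $W\to M$ is a submersion of manifolds. A section of a submersion over an arc extends locally. ∎

In particular, vector fields tangent to $M$ remain tangent to $M$, and unit vectors remain unit vectors.

*Step 1: reduction to a quadratic integral.* Let $x$ be arc length. Extend the unit tangent $e$ and the coefficients of $\Psi$ by Lemma 6.1. For $a,b\in O$ and $u=(b-a)/|b-a|$, we then have
$$\Psi(a,(e_a\cdot u)^2)=\Psi(b,(e_b\cdot u)^2).$$
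Let $b\to a$. For unit vectors $u\in T_aM$ this gives
$$\partial_u\Psi+2(e\cdot u)(\partial_ue\cdot u)\,\Psi_r=0,\qquad r=(e\cdot u)^2 .$$

Along $\gamma$ choose an analytic unit field $\nu\perp e$ tangent to $M$. Substitute $u=\sqrt r\,e\pm\sqrt{1-r}\,\nu$ and add the two equations. With $h=\partial_\nu e\cdot\nu$, the result is
$$\Psi_x+2h(x)(1-r)\Psi_r=0 .$$
Hence $\Psi=\Psi_0\big(U(x)(1-r)\big)$, where $U>0$ solves $U'=2hU$ and $\Psi_0$ is rational and nonconstant. As $\Psi_0$ is monotone on some interval $(0,\varepsilon)$, equation (9) gives, on an arc,
$$U(x)\sin^2\alpha=U(y)\sin^2\beta .$$

If $U$ is constant, then $\alpha=\beta$ for all short chords, by analyticity. Then $\gamma$ is a closed helix by Lemma 2.1. But closed helices are given by trigonometric polynomials, so they are algebraic. Thus $U$ is nonconstant.

*Step 2: a conformal field.* Put $v=\sqrt U\,e$ and $R=b-a$. The last identity reads
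$$\big((v_b-v_a)\cdot R\big)\big((v_b+v_a)\cdot R\big)=(U_b-U_a)|R|^2,\qquad U=|v|^2. \tag{10}$$
Extend $v$ by Lemma 6.1 near a point $a_0$ where $U'\ne0$. Letting $b\to a$ in a tangent direction $w$ gives
$$2(\partial_wv\cdot w)(v\cdot w)=dU(w)\,|w|^2 .$$
So $dU$ vanishes on $v^\perp$. Thus $dU(w)=2\mu\,v\cdot w$ for a function $\mu\ne0$, and then $\partial_wv\cdot w=\mu|w|^2$.

The flow $\varphi_x$ of $v$ is therefore conformal. It preserves $v$, and hence $v^\perp=\ker dU$. So it maps level sets of $U$ to level sets.

*Step 3: an analogue of Ivory's lemma.* Let $a_\varepsilon$ be a regular analytic curve through $a_0$ in a level set of $U$. Put $\gamma_\varepsilon(x)=\varphi_x(a_\varepsilon)$, so that $\gamma_0$ is an arc of the wire. The value $U(x)=U(\gamma_\varepsilon(x))$ does not depend on $\varepsilon$.

By (10), the function $F^\varepsilon(x,y)=|\gamma_\varepsilon(y)-\gamma_0(x)|^2$ satisfies
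$$(F^\varepsilon_y+F^\varepsilon_x)(F^\varepsilon_y-F^\varepsilon_x)=4\big(U(y)-U(x)\big)F^\varepsilon .$$
At the origin, $F^\varepsilon_y+F^\varepsilon_x=2\mu|a_0'|^2\varepsilon^2+O(\varepsilon^3)$, which is nonzero for small $\varepsilon\ne0$. So the equation can be solved for the derivative transverse to the diagonal. An analytic solution is therefore determined by these values on the diagonal.

The function $F^\varepsilon(y,x)$ solves the same equation with the same diagonal values. Hence $F^\varepsilon(x,y)=F^\varepsilon(y,x)$, and by analyticity this holds on a domain independent of $\varepsilon$. Differentiate at $\varepsilon=0$. The field $N=\partial_\varepsilon\gamma_\varepsilon|_{\varepsilon=0}$ is nowhere zero and tangent to $M$, and it satisfies
$$(N_a+N_b)\cdot(b-a)=0\qquad(a,b\in\gamma_0).$$
Extend $N$ by Lemma 6.1 and let $b\to a$. We find $N_a\perp T_aM$, so $N=0$. This contradiction proves (b)$\Rightarrow$(c).

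Conversely, a closed helix has the integral $\Phi=p$. An ellipse has the Joachimsthal integral $\Phi=k^{-2/3}(1-p^2)$. Both curves are algebraic, so they satisfy (a) as well. Theorem 1 is proved. ∎

## 7. The integrable quintic

Write the curve of Theorem 2 as $(X,Z)\in\mathbb R\times\mathbb C$, with $Z=4(e^{ix}+e^{2ix})$. We claim that for $x<y$ the chord length equals
$$\Lambda=f(y)-f(x)+8\sin(y-x),\qquad f(x)=\tan\tfrac x2+4\sin x. \tag{11}$$
(For other space curves with rational chord lengths, built for an arithmetic purpose, see [Q].)

Put $d=\frac{y-x}2$, $\psi=\frac{x+y}2$ and $w=\cos\psi+\cos d=2\cos\frac x2\cos\frac y2>0$. With $\Delta X=X(y)-X(x)$, we have
$$\Lambda-\Delta X=16w\sin d,\qquad \Lambda+\Delta X=4\sin d\,(w^{-1}+4\cos d).$$
Therefore
$$\Lambda^2-(\Delta X)^2=64\sin^2d\,(1+4w\cos d)=64\sin^2d\,\big|1+2e^{i\psi}\cos d\big|^2=|Z(y)-Z(x)|^2 .$$
Moreover,
$$\Lambda=2\sin d\,(4w+w^{-1}+4\cos d)\ge8\sin d\,(1+\cos d)>0 .$$
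This proves (11) and shows that the curve is injective. It is proper, since $|X|\to\infty$ as $|x|\to\pi$.

By (11), the speed is $|\gamma'|=f'+8>0$. Arc length minus chord length equals $8(\delta-\sin\delta)$. Comparison with (1) gives $k^2|\gamma'|^3=32$, so $k$ is positive and nonconstant.

For $x<y<z$, the reflection law $\partial_y\big(\Lambda(x,y)+\Lambda(y,z)\big)=0$ reads $\cos(y-x)=\cos(z-y)$. This proves Theorem 2. ∎

In terms of the angle, the integral is $|\gamma'|(1-\cos\alpha)=8(1-\cos(y-x))$.

## 8. Open sets of periodic orbits

A wire is *nice* [BMT] if no line meets it in three points, no chord is tangent to it, and $L_{xy}\ne0$ off the diagonal. In this section $L$ is the positive chord length. The last condition is equivalent to the original one by [BMT, Lemma 2.3].

We construct a curve $\gamma(s)=(e^{is},z(s))$. Such a curve is automatically a wire satisfying the first two conditions, because it projects diffeomorphically onto a circle. Put $\varphi=2\pi/q$ and $s_j=j\varphi$.

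**Germs with linear dynamics.** For small $\varepsilon>0$ let
$$h(d)=\sqrt{2-2\cos(\varphi+d)+4\varepsilon^2},\qquad c=-h''(0)>0,$$
and put
$$\Lambda(x,y)=h(0)+h'(0)(y-x)+c\Big(xy-\tfrac12(x^2+y^2)\cos\varphi\Big).$$
Then $\Lambda\equiv h(y-x)$ modulo the ideal $(x^2,y^2)$.

Let $\mathcal E$ be the span of $1,x,\dots,x^4,\cos x,\sin x$. Let $\mathcal E_2$ be its five-dimensional subspace of functions that are $O(x^2)$. Then $h(y-x)^2-\Lambda^2$ lies in $\mathcal E_2\otimes\mathcal E+\mathrm{span}(1,x)\otimes\mathcal E_2$. Hence
$$h(y-x)^2-\Lambda(x,y)^2=2\sum_{i=1}^7a_i(x)b_i(y),$$
where in each product one factor has zero 1-jet at $0$. Rescale the two factors inversely so that the other has 1-jet of size at most $\varepsilon^2$. The $\mathbb R^9$-valued germs
$$u=\big(a,\sqrt{\varepsilon^2-|a|^2},0\big),\qquad v=\big(b,0,\sqrt{\varepsilon^2-|b|^2}\big)$$
then have constant length $\varepsilon$ and 1-jets of size $O(\varepsilon)$.

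Split $\mathbb R^{9q}$ into $q$ blocks indexed by $\mathbb Z/q$. Let the germ $z_j(x)$ equal $u(x)$ in block $j$, $v(x)$ in block $j-1$, and zero elsewhere. Since $q\ge3$, the germs $z_j$ and $z_{j+1}$ share only block $j$. So
$$|z_j(x)-z_{j+1}(y)|^2=4\varepsilon^2-2a(x)\cdot b(y).$$

Suppose that $z(s_j+x)=z_j(x)$ for small $x$. Then the chord from $s_j+x$ to $s_{j+1}+y$ has length exactly $\Lambda(x,y)$. For impact points $s_j+x_j$, the reflection law becomes
$$x_{j+1}+x_{j-1}=2x_j\cos\varphi .$$
Every solution of this recurrence is $q$-periodic. This gives an open set of orbits of period $q$.

**Closing the germs up to a nice wire.** Choose a smooth periodic $z^0$, of $C^2$-norm $O(\varepsilon)$, that equals the affine Taylor polynomial of $z_j$ near each $s_j$. Niceness is $C^2$-open [BMT, Theorem 2], so $\gamma^0=(e^{is},z^0)$ is nice for small $\varepsilon$. Fix such an $\varepsilon$.

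Let $\chi_0:\mathbb R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For small $r>0$ put $\chi(x)=\chi_0(\log|x|/\log r)$. Define
$$z(s_j+x)=z^0(s_j+x)+\chi(x)\big(z_j(x)-z^0(s_j+x)\big)\quad\text{for }|x|\le r,$$
and $z=z^0$ elsewhere.

As $r\to0$, both $x\chi'$ and $x^2\chi''$ tend to zero uniformly. So $\gamma\to\gamma^0$ in $C^1$, and near $s_j$
$$\gamma''(s)=\big(-e^{is},\ \chi\,z_j''(0)+o(1)\big).$$

Let $\Pi$ be the orthogonal projection along the chord $(x,y)$. Direct differentiation and Taylor's formula give
$$L\,L_{xy}=-\Pi\gamma'(x)\cdot\Pi\gamma'(y)=\int_x^y\!\!\int_x^y\frac{(y-s)(s'-x)}{(y-x)^2}\,\Pi\gamma''(s)\cdot\Pi\gamma''(s')\,ds\,ds'. \tag{12}$$

The unit vector $n_j=(-e^{is_j},0)$ is orthogonal to $(\gamma^0)'(s_j)$ and to $(0,z_j''(0))$. Let $w_j$ be the component of $(0,z_j''(0))$ orthogonal to $(\gamma^0)'(s_j)$. Then $w_j\perp n_j$.

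For $x,y$ in a small fixed interval around $s_j$ and for small $r$, the vector $\Pi\gamma''(s)$ is uniformly close to $n_j+\chi w_j$. Since $\chi\geq0$, all inner products in (12) are at least $\frac12$. Thus $L_{xy}>0$ for these pairs.

For any other pair, either $\gamma=\gamma^0$ near both endpoints, or the endpoints are a definite distance apart. In both cases $L_{xy}\ne0$ for small $r$, by the first equality in (12) and $C^1$-convergence. So $\gamma$ is nice, and Theorem 3 is proved. ∎
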